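\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coroll}[theorem]{Corollary}

\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\W}{\mathcal{W}}

\begin{document}

\title{Quasi-isometries and Coarse Embeddings of the Torelli Groups, and Quasi-isometries of the Johnson Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a closed, connected, orientable surface of genus $g\geq 3$, and let $\I$ be its Torelli group. We prove that every quasi-isometry of $\I$ is induced by a homeomorphism of $R$, and that every finitely generated group quasi-isometric to $\I$ is virtually isomorphic to $\I$. We prove the same for the Johnson kernel when $g\geq 4$. We prove that if $g\geq 5$, then every coarse embedding of $\I$ into itself is induced by a homeomorphism. When $g\geq 7$ we also classify, up to coarse equivalence, the subgroups of $\I$ that contain a term of its derived series. These include all terms of the Johnson filtration.
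\end{abstract}

{\small Key words: Torelli groups, quasi-isometric rigidity, coarse embeddings, edge-preserving maps}

\section{Introduction}

Throughout, $R$ is a closed, connected, orientable surface of genus $g\geq 3$. We write $Mod_R$ for its mapping class group and $Mod^*_R$ for its extended mapping class group. The Torelli group $\I$ is the kernel of the action of $Mod_R$ on $H_1(R;\mathbb Z)$. The Johnson kernel $\K<\I$ is generated by the Dehn twists about separating curves. The group $\I$ is finitely generated \cite{J}, and so is $\K$ when $g\geq 4$ \cite{EH}, \cite{CEP}.

We fix a left invariant word metric $d$ on $Mod^*_R$ and restrict it to all subgroups. A map $\Phi:G\to G'$ between subgroups is a {\it coarse embedding} if there are nondecreasing, unbounded {\it control functions} $\rho_\pm$ such that
$$\rho_-(d(x,y))\leq d(\Phi(x),\Phi(y))\leq \rho_+(d(x,y))\qquad (x,y\in G).$$
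It is a {\it coarse equivalence} if in addition $G'$ lies in a finite neighborhood of $\Phi(G)$. For finitely generated groups, the coarse equivalences are exactly the quasi-isometries with respect to the groups' own word metrics. We say that $\Phi$ is {\it induced} by $h\in Mod^*_R$ if it is at bounded distance from $x\mapsto hxh^{-1}$. We prove the following.

\begin{theorem}\label{A}
Let $g\geq 3$ and let $G$ be $\I$ or $\K$. Every coarse equivalence $G\to G$ is induced by a unique element of $Mod^*_R$. In particular the quasi-isometry group of $\I$ is $Mod^*_R$, and so is that of $\K$ when $g\geq 4$.
\end{theorem}

\begin{coroll}\label{A2}
Let $G=\I$ and $g\geq 3$, or $G=\K$ and $g\geq 4$. If a finitely generated group $\Gamma$ is quasi-isometric to $G$, then there is a homomorphism $\Gamma\to Mod^*_R$ with finite kernel whose image is commensurable with $G$.
\end{coroll}

\begin{theorem}\label{B}
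Let $g\geq 5$. Every coarse embedding $\I\to\I$ is induced by a unique element of $Mod^*_R$. In particular it is a quasi-isometry.
\end{theorem}

\begin{theorem}\label{C}
Let $g\geq 7$, and let $G,G'$ be subgroups of $\I$, each containing a term of the derived series of $\I$. Every coarse equivalence $G\to G'$ is induced by an element of $Mod^*_R$. Hence $G$ and $G'$ are coarsely equivalent if and only if $hGh^{-1}$ is commensurable with $G'$ for some $h\in Mod^*_R$.
\end{theorem}

Theorem \ref{C} applies to every subgroup between $\K$ and $\I$, and to every term of the Johnson filtration and of the lower central series of $\I$. Theorem \ref{A} fails in genus two, where the Torelli group is free of infinite rank \cite{Me}. We do not know whether the genus bounds in Theorems \ref{B} and \ref{C} are optimal.

Rigidity theorems for graphs of curves were developed in order to control maps between groups. Ivanov \cite{Iv2} computed the automorphisms of the complex of curves and deduced that isomorphisms between finite index subgroups of $Mod^*_R$ are conjugations. Irmak \cite{Ir1} treated injective homomorphisms by means of superinjective maps. Hern\'andez \cite{He} and Irmak \cite{Ir2} then showed that a self-map of the curve graph is induced by a homeomorphism as soon as it sends edges to edges, and \cite{Ir2} proves this for the nonseparating curve graph $\mathcal N(R)$ too. For $\I$ and $\K$, isomorphisms and injections of finite index subgroups were classified by Farb-Ivanov \cite{FI}, Brendle-Margalit \cite{BM1} and Kida \cite{K1}, \cite{K2}. Brendle-Margalit \cite{BM2} classified the isomorphisms for a large class of normal subgroups.

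Quasi-isometric rigidity of $Mod_R$ itself is due to Behrstock-Kleiner-Minsky-Mosher \cite{BKMM} and Hamenst\"adt \cite{Ha}. Bowditch \cite{Bo1} extended it to quasi-isometric embeddings. These results do not apply to $\I$, which is at least exponentially distorted in $Mod_R$ by a theorem of Broaddus-Farb-Putman \cite{BFP}. The closest earlier result that we know is due to Hagen-Sisto \cite{HS}. They proved that a product of $g-1$ nonabelian free groups coarsely embeds in $\K$, while a product of $g$ such groups does not coarsely embed in $\I$. So the quasi-isometry type of $\I$ determines the genus. As far as we know, the quasi-isometries of $\I$ and $\K$ had not been determined in any genus $g\geq3$. Since an injective homomorphism is a coarse embedding, our theorems extend the algebraic results above from homomorphisms to coarse maps.

Like Hagen-Sisto, we study $\I$ through products of $g-1$ trees. We show that each such product in $\I$ singles out a decomposition of $R$ into $g-1$ subsurfaces. This yields an edge-preserving map on a graph of subsurfaces, and our theorems are then reduced to the combinatorial theorems in \cite{K1}, \cite{Ir2} and \cite{BM2}. The passage from products of trees to subsurfaces is modeled on Bowditch's work on the Weil-Petersson metric \cite{Bo2}, and it uses his theorem on products of $\mathbb R$-trees. The idea of using exponential growth to find directions that a coarse embedding does not distort appears in work of Bensaid \cite{Ben}. What makes these methods available for $\I$ is a counting estimate (Lemma \ref{count}) together with a choice of random subtrees (Lemma \ref{random}).

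\section{Subsurface Projections of the Torelli Groups}

We put $k=g-1$, and we denote by $d_\I$ a word metric on $\I$. Curves are essential and simple, and curves and subsurfaces are taken up to isotopy. A {\it domain} is a connected essential subsurface, possibly $R$, other than an annulus or a pair of pants. It is {\it large} if its Euler characteristic is at most $-2$. The remaining domains are the one-holed tori.

We use the following properties of an element of $\I$. If it preserves a multicurve, then it preserves each curve and each complementary component, and its restriction to a component is trivial or of infinite order \cite[Chapter 1]{Iv1}. If it preserves a one-holed torus, then it fixes every curve in that torus, because these curves are determined by their homology classes.

Fix a complete clean marking $\mu$ of $R$. For a domain $V$ and $x\in Mod_R$, let $\pi_V(x)$ be the subsurface projection of $x\mu$ to the curve graph of $V$, which is hyperbolic \cite{MM1}. A multicurve {\it cuts} $V$ if its projection is nonempty. We write $d_V$ for the diameter of the union of two projections. Let $[s]_t$ be $s$ if $s>t$ and $0$ otherwise. There is a constant $M=M(R)\geq1$ with the following properties.

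\begin{enumerate}
\item[(P1)] We have $d_V(x,y)\leq Md(x,y)+M$, and for given $x,y$ only finitely many $V$ satisfy $d_V(x,y)>M$ \cite{MM2}. So for every $m$ there is a finite set $\F_m$ of domains such that $d(x,y)\leq m$ and $d_V(x,y)>M$ imply $x^{-1}V\in\F_m$.

\item[(P2)] If $\partial V$ cuts $V'$ and $\partial V'$ cuts $V$, then $\min\{d_V(x,\partial V'),d_{V'}(x,\partial V)\}\leq M$ for all $x$ \cite{Be}.

\item[(P3)] If $\partial V$ cuts $V'$ and $d_V(x,y)>M$, then $d_{V'}(x,\partial V)\leq d_{V'}(x,y)+M$. After enlarging $M$, this follows from the bounded geodesic image theorem \cite{MM2} if $V\subset V'$, and from (P2) otherwise.

\item[(P4)] There is a map ${\bf m}:Mod_R^3\to Mod_R$ such that, for every $V$, the set $\pi_V({\bf m}(x,y,z))$ is within $M$ of each side of a geodesic triangle on $\pi_V(x),\pi_V(y),\pi_V(z)$ \cite{BeM}.
\end{enumerate}

Let $X$ be the graph whose vertices are the multicurves that cut $R$ into pairs of pants and one-holed tori. An edge either adds one curve or is an elementary move of pants decompositions. The subsurfaces cut by every vertex of $X$ are exactly the large domains. By Vokes \cite{Vo}, $X$ is hierarchically hyperbolic with respect to these domains. Let $d_X(x,y)$ be the distance in $X$ between the bases of $x\mu$ and $y\mu$. Then there is $t_0\geq M$ such that for every $t\geq t_0$
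\begin{equation}\label{df}
d_X(x,y)\asymp\sum_{V\ {\rm large}}[d_V(x,y)]_t,
\end{equation}
with multiplicative and additive errors depending only on $R$ and $t$.

At most $k$ large domains can be pairwise disjoint, so ${\bf m}$ defines a coarse median of rank at most $k$ on $X$ \cite{BHS}. Hence every asymptotic cone $X_\omega$, with the limiting median, has a bi-Lipschitz equivalent complete median metric of rank at most $k$ \cite{Bo1}. We will apply the following theorem to it.

\begin{theorem}[Bowditch {\cite[Section 4]{Bo1}}]\label{bow}
Let $\Delta$ be a product of $k$ complete $\mathbb R$-trees in which every point has valence at least three. A continuous injective map with closed image from $\Delta$ to a complete median metric space of rank at most $k$ is a median homomorphism.
\end{theorem}

The graph $X$ ignores one-holed tori. The next two lemmas show that paths in $\I$ make little progress in them.

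\begin{lemma}\label{one}
For every $\eta>0$ there is $C$ such that $d_W(x,y)\leq\eta\, d_\I(x,y)+C$ for all $x,y\in\I$ and all one-holed tori $W$.
\end{lemma}

\begin{proof}
Choose an integer $l\geq M/\eta$, and choose $m$ so that $d_\I\leq l$ implies $d\leq m$. Take $x=z_0,z_1,\ldots,z_n=y$ in $\I$ with $d_\I(z_j,z_{j+1})\leq l$ and $n\leq d_\I(x,y)/l+1$. Call the step $j$ {\it long} if $d_W(z_j,z_{j+1})>M$. For a long step, $z_j^{-1}W\in\F_m$ by (P1).

Suppose that $i<j$ are long steps with $z_i^{-1}W=z_j^{-1}W$. Then $z_jz_i^{-1}\in\I$ preserves $W$, so it fixes every curve in $W$. Thus $\pi_W(z_j)=\pi_W(z_i)$, and the steps $i,\ldots,j-1$ can be omitted when we apply the triangle inequality. Repeating this leaves at most $|\F_m|$ long steps. So $d_W(x,y)\leq M(n+1)+|\F_m|(Mm+M)$.
\end{proof}

\begin{lemma}\label{all}
For every $\eta>0$ there is $t\geq t_0$ such that $\sum_W[d_W(x,y)]_t\leq\eta\, d_\I(x,y)$ for all $x,y\in\I$, where $W$ runs over the one-holed tori.
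\end{lemma}

\begin{proof}
Let $x=x_0,\ldots,x_r=y$ be a geodesic for $d_\I$. For a torus $W$ with $d_W(x,y)>4M$, let $J_W$ be the set of $i$ for which both $d_W(x_i,x)$ and $d_W(x_i,y)$ exceed $2M$.

Let $W,W'$ be two such tori which are distinct and not disjoint. After possibly exchanging $x$ and $y$ we have $d_W(x,\partial W')>M$. By (P2), $d_{W'}(x,\partial W)\leq M$. So $d_{W'}(y,\partial W)>M$, and hence $d_W(y,\partial W')\leq M$. Now (P2) applied to $x_i$ gives $d_W(x_i,y)\leq 2M$ or $d_{W'}(x_i,x)\leq 2M$. Thus $J_W\cap J_{W'}=\emptyset$. It follows that $\sum_W|J_W|\leq gr$.

Let $i$ be the last index with $d_W(x_i,x)\leq 2M$, and let $j$ be the first later index with $d_W(x_j,y)\leq 2M$. The indices strictly between them lie in $J_W$. By Lemma \ref{one},
$$d_W(x,y)\leq 4M+\frac{\eta}{2g}(|J_W|+1)+C,$$
where $C$ depends only on $\eta$. So if $t$ is large, then $d_W(x,y)>t$ implies $d_W(x,y)\leq\eta|J_W|/g$. We sum over $W$.
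\end{proof}

\begin{lemma}\label{count}
For every $\delta>0$ there are $\varepsilon>0$ and $A$ such that for all $x\in\I$ and $r\geq0$
$$\#\{y\in\I: d_\I(x,y)\leq r,\ d_X(x,y)\leq\varepsilon r\}\leq Ae^{\delta r}.$$
\end{lemma}

\begin{proof}
Here $C$ denotes constants independent of $\delta,x,y,r$. Let $y$ be in the set, and take a hierarchy from $x\mu$ to $y\mu$. We use the following facts from \cite[Sections 4--6]{MM2}. A subsurface supports at most one geodesic of the hierarchy, and a geodesic supported in $V$ has length at most $d_V(x,y)+C$. Every support other than $R$ is a component domain of a simplex of a geodesic with larger support. A resolution of the hierarchy gives a sequence of at most $C(r+1)$ markings from $x\mu$ to $y\mu$, with consecutive terms within $C$ in the marking graph. Along it the base changes at most $\ell$ times, where $\ell$ is the total length of the nonannular geodesics.

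For $j\geq1$, let $n_j$ and $\ell_j$ be the number and the total length of the geodesics whose support has complexity $j$. Then $n_{3g-3}=1$, and $n_j\leq C\sum_{i>j}(n_i+\ell_i)$ for smaller $j$. Domains of complexity $j\geq2$ are large, so (\ref{df}) gives $\ell_j\leq C(n_j+d_X(x,y)+1)$ for $j\geq2$. By downward induction, $n_j\leq C(d_X(x,y)+1)$ for all $j\geq1$.

Let $\eta>0$ and take $t$ from Lemma \ref{all}. Summing over all domains $V$, we get
$$\ell\leq(t+C)\sum_jn_j+\sum_V[d_V(x,y)]_t\leq C_\eta(\varepsilon r+1)+\eta r,$$
where $C_\eta$ depends only on $\eta$. We take $\varepsilon=\eta/C_\eta$ and $p=\lceil2\eta r+C_\eta\rceil+1$.

The sequence of markings now splits into $p$ runs, some possibly empty. The $i$-th run consists of $m_i\geq0$ steps with constant base, followed by at most one more step. Markings with the same base differ by twisting about its $3g-3$ curves. So, given $m_i$ and the start of the run, there are at most $C(m_i+1)^{3g-3}$ possibilities for its end. Also $\sum m_i\leq C(r+1)$. Hence for every $\beta>0$ the number of possibilities for $y\mu$ is at most
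$$e^{\beta C(r+1)}\Big(\sum_{m\geq0}C(m+1)^{3g-3}e^{-\beta m}\Big)^p.$$
Choose $\beta$ with $\beta C\leq\delta/2$. Then choose $\eta$ so small that the second factor is at most a constant times $e^{\delta r/2}$. The lemma follows, since $\mu$ has finite stabilizer.
\end{proof}

\section{Edge-preserving Maps Induced by Coarse Embeddings}

A {\it decomposition} is a multicurve that cuts $R$ into $k$ pieces of Euler characteristic $-2$, in such a way that every curve borders two different pieces. A {\it block} is a piece of some decomposition. It is a two-holed torus or a four-holed sphere. Its boundary curves are nonseparating, since the sides of a separating curve have odd Euler characteristic. Two blocks of a decomposition are {\it adjacent} if they share a boundary curve. We record four elementary facts.

\begin{enumerate}
\item[(B1)] A large domain $V$ lies in at most one block. Such a block must be the union of $V$ and the annular components of its complement.

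\item[(B2)] If $V_1,\ldots,V_k$ are disjoint large domains, then their complement consists of annuli. So they lie in the $k$ blocks of a decomposition, and the block containing $V_i$ is the only nonannular component of the complement of the other $V_j$. In particular, $k-1$ blocks of a decomposition determine the last one.

\item[(B3)] Disjoint domains of Euler characteristic $-2$, none of which has an annular complementary component, are blocks of a common decomposition if every component of the complement of their union has even Euler characteristic. To see this, cut two-holed tori or four-holed spheres from these components one at a time, keeping the remainder connected, and apply (B2).

\item[(B4)] If two blocks of a decomposition are not adjacent, then the other $k-2$ blocks determine the decomposition. If they are adjacent, then the powers of a Dehn twist supported in their union carry each of the two to infinitely many blocks, and fix the other $k-2$.
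\end{enumerate}

For a block $U$ we measure the progress made outside $U$ by
$$s_U(x,y)=\sum_{V\ {\rm large},\ V\not\subset U}[d_V(x,y)]_t.$$
The threshold $t\geq t_0$ depends only on $R$. It is fixed in the next proof. Let $Q=\{0,1\}^k$ with its usual median, and let $v_1,\ldots,v_k$ be the neighbors of $0$.

\begin{lemma}\label{cube}
Let $X_\omega$ be an asymptotic cone with ultrafilter $\omega$ and scales $r_n$. Suppose that the maps $q_n:Q\to Mod_R$ converge to an injective median homomorphism $Q\to X_\omega$. Then for $\omega$-almost every $n$ there is a decomposition with blocks $U^n_1,\ldots,U^n_k$ such that $\lim_\omega s_{U_i^n}(q_n(0),q_n(v_i))/r_n=0$ for every $i$.
\end{lemma}

\begin{proof}
We omit the index $n$ from $q_n$. The constants in $O(\cdot)$ depend only on $R$. For a large domain $V$, let $E_V$ be the maximum of $t_0$ and the numbers
$$d_V\big({\bf m}(q(a),q(b),q(c)),\,q({\rm med}(a,b,c))\big),\qquad a,b,c\in Q.$$
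By (\ref{df}), the sum of those $E_V$ that exceed $t_0$ is $o(r_n)$ along $\omega$.

Project the four vertices of a square of $Q$ to the curve graph of $V$. By (P4), the ends of each diagonal lie within $O(E_V)$ of a geodesic joining the ends of the other diagonal. So the two diagonals have the same ends up to $O(E_V)$. Thus two opposite sides have length $O(E_V)$, and the lengths of the other two differ by $O(E_V)$. It follows that parallel edges of $Q$ have the same $d_V$-length up to $O(E_V)$, and that this length is $O(E_V)$ in all directions but at most one.

Say that $V$ has {\it type} $i$ if $d_V(q(0),q(v_i))>C_1E_V$, where $C_1=C_1(R)$ is large compared with the implied constants. No domain has two types. Suppose that $V$ has type $i$, that $V'$ has type $j\neq i$, and that $\partial V$ cuts $V'$. The edges in direction $i$ at $0$ and at $v_j$ have $d_V$-length greater than $M$ and $d_{V'}$-length $O(E_{V'})$. By (P3), both $\pi_{V'}(q(0))$ and $\pi_{V'}(q(v_j))$ are within $O(E_{V'})$ of the projection of $\partial V$. This contradicts the type of $V'$. By symmetry $\partial V'$ does not cut $V$ either. So domains of different types are disjoint.

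We set $t=C_1t_0$. If $V$ does not have type $i$ and $d_V(q(0),q(v_i))>t$, then $E_V>t_0$. So the domains not of type $i$ contribute $o(r_n)$ to $\sum_V[d_V(q(0),q(v_i))]_t$. By injectivity and (\ref{df}), the whole sum is at least a positive multiple of $r_n$. Hence every type occurs. Choose one domain of each type, and let $U^n_i$ be the blocks given by (B2). Every domain of type $i$ lies in $U_i^n$, which proves the lemma.
\end{proof}

\begin{lemma}\label{unique}
There is $C=C(R)$ such that for distinct blocks $U,U'$ and all $x,y,x',y'$
$$d_X(x,y)\leq C\big(s_U(x,y)+s_{U'}(x',y')+d_X(x,x')+d_X(y,y')+1\big).$$
\end{lemma}

\begin{proof}
We use (\ref{df}) with threshold $3t$. The domains not in $U$ contribute at most $s_U(x,y)$. A large domain $V\subset U$ does not lie in $U'$, by (B1), and
$$[d_V(x,y)]_{3t}\leq3\big([d_V(x,x')]_t+[d_V(x',y')]_t+[d_V(y',y)]_t\big).$$
We sum over $V$ and use (\ref{df}) again.
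\end{proof}

Let $T$ be the free group of rank two, viewed as the vertex set of its Cayley tree. Products carry the maximum metric. A map $f:T^k\to\I$ is {\it $L$-regular} if it is $L$-Lipschitz for $d_\I$ and each fiber has at most $L$ elements.

Let $D$ be the following tree with root $o$. The root has three children. A vertex of depth $n\geq1$ has two children if $n$ is a square, and one child otherwise. A {\it random embedding} $D\to T$ sends $o$ to $1$, and sends the children of each vertex to distinct children of its image, all choices being uniform and independent. It is an isometric embedding. Let $e:D^k\to T^k$ be the product of $k$ independent random embeddings. We also write $o$ for the base point of $D^k$, and we put $|y|=d(o,y)$. The $i$-th {\it axis} of $D^k$ or $T^k$ is the copy of the $i$-th factor through the base point.

\begin{lemma}\label{random}
For every $L$ there is $\varepsilon>0$ with the following property. Let $f$ be $L$-regular. Call $e$ {\it $K$-good} for $f$ if $u=f\circ e$ satisfies
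$$d_X(u(y),u(y'))\geq\varepsilon\, d(y,y')\quad\mbox{whenever}\quad d(y,y')\geq K\big(1+\sqrt{\max\{|y|,|y'|\}}\big).$$
Then the probability that $e$ is $K$-good tends to $1$ as $K\to\infty$, uniformly in $f$.
\end{lemma}

\begin{proof}
By Lemma \ref{count} with $\delta=1/(8L)$, there are $\varepsilon$ and $C$ such that for all $w\in T^k$ and $m\geq0$, at most $Ce^{m/8}$ points $w'$ satisfy $d(w,w')\leq m$ and $d_X(f(w),f(w'))\leq\varepsilon m$.

Let $d(y,y')=m\geq 1$, and choose $i$ with $d(y_i,y_i')=m$. We may assume that $y_i'$ is at least as deep as $y_i$. Then at least $m/2$ edges of the path from the root to $y_i'$ are not on the path to $y_i$. So, conditioned on $e(y)$, the point $e(y')$ takes any given value with probability at most $2^{-m/2}$. Hence $d_X(u(y),u(y'))\leq\varepsilon m$ has probability at most $Ce^{-m/5}$.

The tree $D$ has $O(e^{\sqrt n})$ vertices of depth at most $n$. So the probability that $e$ is not $K$-good is at most a constant times $\sum_n\exp(2k\sqrt n-K(1+\sqrt n)/5)$. This tends to $0$.
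\end{proof}

\begin{lemma}\label{scales}
For all $L,K$ there are a function $\kappa(r)=o(r)$ and a finite set $\F$ of blocks with the following property. If $e$ is $K$-good for an $L$-regular map $f$ and $u=f\circ e$, then there is a decomposition with blocks $U_1,\ldots,U_k$ such that $f(1)^{-1}U_i\in\F$ and
\begin{equation}\label{out}
s_{U_i}(u(o),u(y))\leq\kappa(|y|)\quad\mbox{for all $y$ on the $i$-th axis.}
\end{equation}
\end{lemma}

\begin{proof}
Claim: For every $\eta>0$ there is $r(\eta)$, depending also on $L$ and $K$, with the following property. If $r\geq r(\eta)$ and $y_i$ is a vertex of depth $r$ on the $i$-th axis for each $i$, then some decomposition has blocks $U_i$ with $s_{U_i}(u(o),u(y_i))\leq\eta r$ for all $i$.

Proof of Claim: Otherwise there are counterexamples $u_n,y_i^n$ with depths $r_n\to\infty$. Form the asymptotic cones with scales $r_n$ and base points $o$ and $u_n(o)$. The cone $D_\omega$ is a complete $\mathbb R$-tree. A vertex of $D$ of depth $m$ is within $O(\sqrt m)$ of a branch point, so every point of $D_\omega$ has valence at least three. By goodness the $u_n$ converge to a bi-Lipschitz embedding $D_\omega^k\to X_\omega$. Its image is complete, and so closed. By Theorem \ref{bow} it is a median homomorphism. Lemma \ref{cube}, applied to the cubes spanned by $o,y^n_1,\ldots,y^n_k$, gives a contradiction.

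For large $r$ we have $d_X(u(o),u(y_i))\geq\varepsilon r$. So by Lemma \ref{unique} we can fix $\eta_0>0$ and $r_0\geq r(\eta_0)$, depending only on $L$ and $K$, so that the following holds for $r\geq r_0$. The inequality $s_{U_i}(u(o),u(y_i))\leq\eta_0r$ determines $U_i$ from $y_i$, and the children of $y_i$ determine the same block. Replacing one $y_i$ by another vertex of the same depth leaves the other $k-1$ blocks unchanged. By (B2) it leaves $U_i$ unchanged too. So a single decomposition serves for all $r\geq r_0$ and all $y_i$. By uniqueness it is also the one that the Claim gives for $\eta<\eta_0$. This proves (\ref{out}).

If $\eta_0$ was taken small and $r_0$ large, then by (\ref{df}) some large $V\subset U_i$ has $d_V(u(o),u(y_i))>t$, where $|y_i|=r_0$. By (P1), $f(1)^{-1}V$ lies in a finite set depending only on $L$ and $K$. By (B1) the same holds for $f(1)^{-1}U_i$.
\end{proof}

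\begin{lemma}\label{blocks}
Let $f$ be $L$-regular. For almost every $e$, Lemma \ref{scales} gives the same blocks $U_1(f),\ldots,U_k(f)$. Moreover,

(i) $f(1)^{-1}U_i(f)$ lies in a finite set depending only on $L$;

(ii) if a regular map $f'$ is at bounded distance from $f$ on the $i$-th axis, then $U_i(f')=U_i(f)$.
\end{lemma}

\begin{proof}
Almost every $e$ is $K$-good for some $K$. By (\ref{out}) and Lemma \ref{unique}, the block $U_i$ is determined by the restriction of $u$ to the $i$-th axis, up to bounded distance. So two good embeddings that differ in only one factor have $k-1$ blocks in common, and hence all $k$. For almost every pair $(e,e')$, all $2^k$ embeddings formed from the factors of $e$ and $e'$ are good. Then $e$ and $e'$ give the same blocks, and the first statement follows from Fubini's theorem. For (i), take $K=K(L)$ such that $K$-good embeddings have positive probability. For (ii), use the same $e$ for $f$ and $f'$.
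\end{proof}

Call a subgroup $G<\I$ {\it ample} if, for every large domain $V$, the elements of $G$ supported in $V$ include a free group of rank two and an element that is pseudo-Anosov on $V$.

\begin{lemma}\label{ample}
A subgroup of $\I$ that contains a term of the derived series of $\I$ is ample. In particular $\I$ and $\K$ are ample.
\end{lemma}

\begin{proof}
A large domain $V$ contains a four-holed sphere. The twists about two distinct curves in this sphere generate a free group $F$. The curves have algebraic intersection number zero, so $[F,F]<\I$. Hence each derived subgroup $\I^{(m)}$ contains a nonabelian subgroup of $F$. The elements of $\I^{(m)}$ supported in $V$ therefore give an infinite normal subgroup of the pure mapping class group of $V$. Such a subgroup contains a pseudo-Anosov element \cite{Iv1}. Finally, $\I/\K$ is abelian \cite{J}.
\end{proof}

\begin{theorem}\label{star}
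Let $G$ be ample and let $\Phi:G\to\I$ be a coarse embedding. There is a map $\Phi_*$ from blocks to blocks that sends the $k$ blocks of any decomposition $\sigma$ to the $k$ blocks of a decomposition $\Phi_*\sigma$. For every block $W$ there is a finite set $\F(W)$, depending only on $W$, $G$ and the control functions, such that
\begin{equation}\label{fin}
\Phi(x)^{-1}\Phi_*(xW)\in\F(W)\qquad(x\in G).
\end{equation}
\end{theorem}

\begin{proof}
Let $W_1,\ldots,W_k$ be the blocks of a decomposition. Choose copies $F_i<G$ of $T$ supported in $W_i$. They commute and have trivial centers, so they generate their direct product, which we identify with $T^k$. For $x\in G$ put $f_x(w)=\Phi(xw)$. These maps are $L$-regular, where $L$ depends only on the $F_i$ and the control functions.

Define $\Phi_*(W_i)=U_i(f_1)$. The order of the factors plays no role. By Lemma \ref{blocks} (ii), this block does not depend on the other $W_j$ and $F_j$. By the same statement the other $k-1$ blocks do not depend on $F_i$, and so by (B2) neither does this one. Thus $\Phi_*$ is well defined.

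The map $f_x$ is at bounded distance from $w\mapsto\Phi(xwx^{-1})$, and $xF_ix^{-1}$ is supported in $xW_i$. So $U_i(f_x)=\Phi_*(xW_i)$, and (\ref{fin}) follows from Lemma \ref{blocks} (i).
\end{proof}

In particular, $\Phi_*$ is an edge-preserving map of the graph whose vertices are the blocks and whose edges join blocks of a common decomposition.

\section{Quasi-isometries of the Torelli Groups and the Johnson Kernels}

For subsets of $Mod^*_R$ we write $A\prec B$ if $A$ lies in a finite neighborhood of $B$, and $A\approx B$ if also $B\prec A$. If $A$ and $B$ are subgroups, then $A\prec B$ exactly when $A\cap B$ has finite index in $A$. Moreover $Y\prec A$ and $Y\prec B$ imply $Y\prec A\cap B$ \cite[Section 2]{MSW}. For a finite set $\W$ of blocks, let $G_\W$ be the subgroup of $G$ that fixes every member of $\W$. In the setting of Theorem \ref{star}, suppose that $\Phi$ takes values in a subgroup $G'$. By (\ref{fin}), the set $\Phi(G_\W)$ lies in finitely many right cosets of $G'_{\Phi_*\W}$. So
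\begin{equation}\label{stab}
\Phi(G_\W)\prec G'_{\Phi_*\W}.
\end{equation}

\begin{lemma}\label{inverse}
Let $\Phi:G\to G'$ be a coarse equivalence of ample groups, with coarse inverse $\Psi$. Then $\Phi(G_\W)\approx G'_{\Phi_*\W}$ for all $\W$. If $g\geq4$, then $\Phi_*$ and $\Psi_*$ are inverse bijections.
\end{lemma}

\begin{proof}
Let $W$ be a block and let $W'=\Psi_*\Phi_*W$. Suppose that $x\in G$ fixes $W$. Then $\Phi_*W=\Phi(x)U$ for some $U\in\F(W)$. By (\ref{fin}) for $\Psi$, the block $\Psi(\Phi(x))^{-1}W'$ lies in a finite set independent of $x$. Hence so does $x^{-1}W'$. So $W'$ has a finite orbit under the stabilizer of $W$ in $G$.

All components of $R\setminus\partial W$ are large. So this stabilizer contains a pseudo-Anosov element on each of them, and therefore $\partial W'\subset\partial W$. Thus $W'$ is $W$ or a component of the complement of $W$.

If $g=3$, this shows that $W$ and $W'$ have the same stabilizer in $G$. If $g\geq4$, it shows that $\Psi_*\Phi_*$ fixes every block with connected complement. If we had $W'\neq W$, then $W'$ would be such a block, and it would lie in a decomposition with $W$. Both blocks would be sent to $W'$, contrary to Theorem \ref{star}. So $\Psi_*\Phi_*$ is the identity when $g\geq 4$, and by symmetry so is $\Phi_*\Psi_*$. In all cases (\ref{stab}) gives $\Psi(G'_{\Phi_*\W})\prec G_\W$, and the lemma follows.
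\end{proof}

\begin{lemma}\label{finish}
Let $\Phi:G\to\I$ be a map, let $h\in Mod^*_R$, and let $c_1,\ldots,c_m$ be curves that fill $R$. Suppose that the curves $\Phi(x)^{-1}hx(c_j)$, for $x\in G$, all lie in a finite set $\mathcal E$. Then $d(\Phi(x),hx)$ is bounded in terms of $\mathcal E$ and the $c_j$. In particular $\Phi$ is induced by $h$.
\end{lemma}

\begin{proof}
A filling system of curves has finite stabilizer, so only finitely many elements of $Mod^*_R$ send every $c_j$ into $\mathcal E$. Also $d(hx,hxh^{-1})$ does not depend on $x$.
\end{proof}

For the rest of this section $G$ is $\I$ or $\K$. Let $\mathcal T(\I)$ be the graph whose vertices are the separating curves and the bounding pairs, two vertices being joined when their geometric intersection number is zero. Let $\mathcal T(\K)$ be the subgraph spanned by the separating curves. For $g\geq3$, every automorphism of $\mathcal T(G)$ is induced by a unique element of $Mod^*_R$; see \cite{K1} and the earlier \cite{FI}, \cite{BM1}.

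For a vertex $\alpha$, let $t_\alpha$ be the Dehn twist or a bounding pair map on $\alpha$. For a multicurve $\tau$, let $\Lambda_\tau$ be the group of multitwists about $\tau$ that lie in $\I$. The group $G\cap\Lambda_\tau$ is generated by the elements $t_\alpha$, where $\alpha\subset\tau$ is a vertex of $\mathcal T(G)$; see \cite{Va} for $\I$ and \cite[Appendix]{BBM} for $\K$.

\begin{lemma}\label{cyclic}
The groups $G_\W$ that are coarsely equivalent to $\mathbb Z$ are exactly the groups $\langle t_\alpha\rangle$, where $\alpha$ is a vertex of $\mathcal T(G)$.
\end{lemma}

\begin{proof}
Let $Z$ be the subsurface filled by the boundaries of the members of $\W$, and let $\tau=\partial Z$. If a complementary component of $Z$ is large, then $G_\W$ contains a nonabelian free group. Otherwise these components are annuli, pairs of pants and one-holed tori. An element of $G_\W$ then has finite order on each component of $R\setminus\tau$, so it is a multitwist about $\tau$. Thus $G_\W=G\cap\Lambda_\tau$. If this group has rank one, it is some $\langle t_\alpha\rangle$.

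Conversely, let $\alpha$ be a vertex and let $A$ be a large component of $R\setminus\alpha$. There is a block whose boundary misses $\alpha$ and contains a nonperipheral curve of $A$. Indeed, if $A$ has genus at least two, we take a two-holed torus with connected complement in $A$. Otherwise $\alpha=\{a,b\}$ is a bounding pair. On each side of $\alpha$ we then take a pair of pants that contains $a$ in its boundary and has connected complement in that side. The union of the two is a block, by (B3).

Applying mapping classes supported in $A$, we get finitely many such blocks whose boundaries fill $A$. Doing this for each large side gives a set $\W$ for which $Z$ is the union of the large sides. Then $G_\W=G\cap\Lambda_\alpha=\langle t_\alpha\rangle$.
\end{proof}

\begin{theorem}\label{AA}
Let $g\geq3$ and let $G$ be $\I$ or $\K$. Every coarse equivalence $\Phi:G\to G$ is induced by a unique $h\in Mod^*_R$. Moreover $d(\Phi(x),hx)$ is bounded in terms of the control functions.
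\end{theorem}

\begin{proof}
By Lemmas \ref{inverse} and \ref{cyclic}, for each vertex $\alpha$ of $\mathcal T(G)$ there is a vertex $\theta(\alpha)$ with $\Phi(\langle t_\alpha\rangle)\approx\langle t_{\theta(\alpha)}\rangle$. Distinct vertices give incommensurable cyclic groups. So $\theta$ is well defined, and a coarse inverse of $\Phi$ gives its inverse.

Fix $\alpha$, and fix $\W$ with $G_\W=\langle t_\alpha\rangle$. For $x\in G$ we have $G_{x\W}=\langle t_{x\alpha}\rangle$, so $G_{\Phi_*(x\W)}=\langle t_{\theta(x\alpha)}\rangle$. Thus the set $\Phi(x)^{-1}\Phi_*(x\W)$ determines the vertex $\Phi(x)^{-1}\theta(x\alpha)$. By (\ref{fin}),
\begin{equation}\label{fin2}
\Phi(x)^{-1}\theta(x\alpha)\in\F(\alpha)\qquad(x\in G),
\end{equation}
where $\F(\alpha)$ is a finite set depending only on $\alpha$ and the control functions.

Suppose that $\beta$ is joined to $\alpha$. Taking $x\in\langle t_\beta\rangle$ in (\ref{fin2}), we see that $\theta(\alpha)$ has a finite orbit under $\langle t_{\theta(\beta)}\rangle$. So $\theta(\alpha)$ and $\theta(\beta)$ have intersection number zero. Hence $\theta$ is edge-preserving, and likewise so is $\theta^{-1}$. Therefore $\theta$ is induced by some $h\in Mod^*_R$. We apply (\ref{fin2}) and Lemma \ref{finish} to a fixed filling system of separating curves.

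Any element that induces $\Phi$ sends $\alpha$ to $\theta(\alpha)$ for every $\alpha$. So $h$ is unique.
\end{proof}

This proves Theorem \ref{A}, since conjugation by an element of $Mod_R^*$ is an automorphism of $G$.

\begin{proof}[Proof of Corollary \ref{A2}]
The left translations of $\Gamma$ give quasi-isometries $\Phi_\gamma$ of $G$ with uniform constants. Let $h_\gamma$ induce $\Phi_\gamma$. By uniqueness, $\gamma\mapsto h_\gamma$ is a homomorphism. By Theorem \ref{AA}, $d(\Phi_\gamma(1),h_\gamma)$ is uniformly bounded. The map $\gamma\mapsto\Phi_\gamma(1)$ is a quasi-isometry $\Gamma\to G$. So the kernel is finite and the image $H$ satisfies $H\approx G$. Hence $H$ and $G$ are commensurable.
\end{proof}

\section{Coarse Embeddings of the Torelli Groups}

In this section $g\geq5$ and $\Phi:\I\to\I$ is a coarse embedding. We no longer have an inverse, so we cannot expect to produce a graph automorphism directly. Instead we construct an edge-preserving self-map of $\mathcal N(R)$, the graph of nonseparating curves with edges given by disjointness. Every such map is induced by a homeomorphism, by Irmak \cite[Theorem 1.1]{Ir2}.

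\begin{lemma}\label{center}
For every decomposition $\sigma$ we have $\Phi(\Lambda_\sigma)\prec\Lambda_{\Phi_*\sigma}$.
\end{lemma}

\begin{proof}
Take $W_i$ and $F_i$ as in the proof of Theorem \ref{star}. Let $U_i=\Phi_*W_i$, and let $H<\I$ be the subgroup that fixes every $U_i$. By (\ref{stab}), after a bounded change $\Phi$ maps $\Lambda_\sigma F_1\cdots F_k$ into $H$. For $z\in\Lambda_\sigma$, the maps $f_z(w)=\Phi(zw)$ are $L$-regular with a common $L$. Since $z$ commutes with $w$, each is at bounded distance from $f_1$, and so has blocks $U_i$. Below, {\it uniform} means independent of $z$.

Let $p_i$ be the restriction homomorphism from $H$ to the pure mapping class group of the interior of $U_i$. Its image lies in a free group $P_i$ of rank two. For a four-holed sphere, $P_i$ is the whole pure mapping class group. For a two-holed torus, $P_i$ is the kernel of the map to $SL_2(\mathbb Z)$, which is free by the Birman exact sequence. The common kernel of the $p_i$ is $\Lambda_{\Phi_*\sigma}$. So it suffices to show that $p_i(\Phi(z))$ is uniformly bounded in the Cayley tree of $P_i$. We note that for $x,y\in H$, the finite sum of $[d_V(x,y)]_t$ over the large $V\subset U_i$ depends only on $p_i(x^{-1}y)$.

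By Lemma \ref{random} there is a uniform $K$ such that, with positive probability, $e$ is $K$-good for both $f_1$ and $f_z$. Choose such an $e$ which gives the blocks $U_i$ for both maps. Let $u$ be $f_1\circ e$ or $f_z\circ e$. Let $\gamma_1,\gamma_2,\gamma_3$ be rays in the $i$-th axis of $D^k$ that leave $o$ by different edges. The sequences $a_j(r)=p_i(u(\gamma_j(r)))$ have steps bounded by a uniform $L'$. By goodness, (\ref{df}) and (\ref{out}), each of them eventually leaves every finite set. So $a_j$ converges to an end $\xi_j$ of the tree. The ends $\xi_j$ are the same for both choices of $u$.

Suppose that $j\neq j'$ and that $a_j(r)$ is within $2L'$ of $a_{j'}(r')$. Apply (\ref{df}) with threshold $2t$ to $u(\gamma_j(r))$ and $u(\gamma_{j'}(r'))$. The domains in $U_i$ contribute a uniformly bounded amount. The others contribute at most $2\kappa(r)+2\kappa(r')$, by (\ref{out}). On the other hand, goodness gives a distance of at least $\varepsilon(r+r')$ when $r+r'$ is large. So $r+r'$ is uniformly bounded.

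The ray from $p_i(u(o))$ to $\xi_j$ lies within $L'$ of the sequence $a_j$. Hence any two of these three rays share only a segment of uniformly bounded length. So the ends $\xi_j$ are distinct, and their center is uniformly close to $p_i(u(o))$. Thus $p_i(\Phi(z))$ is uniformly close to $p_i(\Phi(1))$.
\end{proof}

A {\it cycle} is a multicurve of at least two curves, any two of which form a bounding pair. A cycle of $m$ curves cuts $R$ into $m$ pieces. Each piece has two boundary components, and their genera are positive and sum to $k$. So a cycle of $k$ curves is a decomposition into two-holed tori, and it is contained in no other decomposition. Every cycle is the intersection of two cycles of $k$ curves.

\begin{lemma}\label{pairs}
There is an injective map $\theta$ from bounding pairs to bounding pairs with $\Phi(\Lambda_\alpha)\approx\Lambda_{\theta(\alpha)}$. It has the following properties.

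(i) If $\alpha$ lies in a decomposition $\sigma$, then $\theta(\alpha)\subset\Phi_*\sigma$.

(ii) The three pairs in a cycle of three curves are sent to the three pairs in such a cycle.

(iii) If $\alpha=\sigma_1\cap\sigma_2$ for cycles $\sigma_1,\sigma_2$ of $k$ curves, then $\theta(\alpha)$ is the only bounding pair in $\Phi_*\sigma_1\cap\Phi_*\sigma_2$.
\end{lemma}

\begin{proof}
If $\tau$ consists of nonseparating curves, then the rank of $\Lambda_\tau$ is $|\tau|$ minus the number of homology classes, up to sign, that occur in $\tau$. The curves of a decomposition $\sigma$ span a subspace of homology of dimension $|\sigma|-k+1$. So $\Lambda_\sigma$ has rank at most $k-1$, with equality if $\sigma$ is a cycle. A coarse embedding $\mathbb Z^m\to\mathbb Z^l$ with $l\leq m$ is a coarse equivalence, and then $l=m$; see \cite{DK}. So Lemma \ref{center} gives $\Phi(\Lambda_\sigma)\approx\Lambda_{\Phi_*\sigma}$ for every cycle $\sigma$ of $k$ curves.

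Let $\tau=\sigma_1\cap\sigma_2$ be a cycle, with $\sigma_1,\sigma_2$ as in (iii), and let $\tau'=\Phi_*\sigma_1\cap\Phi_*\sigma_2$. We have $\Lambda_\tau=\Lambda_{\sigma_1}\cap\Lambda_{\sigma_2}$, and similarly for $\tau'$. So $\Phi(\Lambda_\tau)\prec\Lambda_{\tau'}$. Conversely, a point of $\Lambda_{\tau'}$ is boundedly close to $\Phi(z_1)$ and $\Phi(z_2)$ for some $z_j\in\Lambda_{\sigma_j}$. Then $z_1$ is boundedly close to $z_2$, and hence to $\Lambda_\tau$. So $\Phi(\Lambda_\tau)\approx\Lambda_{\tau'}$, and $\Lambda_{\tau'}$ has rank $|\tau|-1$.

The case $|\tau|=2$ defines $\theta$ and gives (iii). The map $\theta$ is injective because $\Phi$ is a coarse embedding. Part (i) follows from Lemma \ref{center}. If $|\tau|=3$, then $\Lambda_{\tau'}$ has rank two and $\tau'$ contains three distinct bounding pairs. By the rank formula they lie in one cycle of three curves.
\end{proof}

Let $\Sigma_m$ be a surface of genus $m$ with two boundary components $\partial_+,\partial_-$. Let $\mathcal S_m$ be the graph of nonperipheral curves that separate $\partial_+$ from $\partial_-$, with edges given by disjointness. It is nonempty exactly when $m\geq2$.

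\begin{lemma}\label{conn}
The graph $\mathcal S_m$ is connected for $m\geq3$.
\end{lemma}

\begin{proof}
We use Putman's method \cite{P}. Take a chain $c_1,\ldots,c_{2m+1}$ that cuts $\Sigma_m$ into two annuli $A_\pm\supset\partial_\pm$. Modulo boundary twists, the pure mapping class group is generated by the twists about the $c_i$ and three more curves $b,b_+,b_-$; see \cite[Section 4.4]{FM}. Here $b$ is the boundary curve of a neighborhood of $c_1\cup c_2\cup c_3$ that lies in $A_-\cup c_4$. The curve $b_\pm\subset A_\pm\cup c_{2m}$ bounds a pair of pants with $c_{2m+1}$ and $\partial_\pm$.

Join $c_1$ to $\partial_+$ by an arc in $A_+$. Let $v$ be the inner boundary curve of a neighborhood of the union of $c_1$, $c_2$, this arc and $\partial_+$. Every vertex is equal or joined to a vertex in the orbit of $v$. So it suffices to connect $v$ to its image under each generator.

Only the twists about $c_3$ and $b_+$ move $v$. Form a vertex $v'$ in the same way from $c_{2m}\cup c_{2m+1}$, an arc in $A_-$, and $\partial_-$. It misses $v$ and $c_3$, so it is joined to $v$ and to $t_{c_3}(v)$. The vertex formed from $c_4\cup c_5$, an arc in $A_-$, and $\partial_-$ does the same for $b_+$.
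\end{proof}

\begin{lemma}\label{lambda}
There is a map $\lambda$ from nonseparating curves to nonseparating curves such that $\theta(\{a,b\})=\{\lambda(a),\lambda(b)\}$ for every bounding pair. If a block $W$ is a two-holed torus, then $\Phi_*W$ is the two-holed torus bounded by $\lambda(\partial W)$.
\end{lemma}

\begin{proof}
Fix $a$. The curves that form a bounding pair with $a$ span a copy of $\mathcal S_k$. By Lemma \ref{pairs} (ii), we can label each edge $\{b,c\}$ of this graph by the unique curve in $\theta(\{a,b\})\cap\theta(\{a,c\})$.

The edges of a triangle $\{b,c,c'\}$ have the same label. Otherwise $\theta(\{a,c'\})$ would be the third pair in the cycle $\theta(\{a,b\})\cup\theta(\{a,c\})$. That pair is $\theta(\{b,c\})$, which contradicts injectivity.

The link of a vertex is the join of $\mathcal S_j$ and $\mathcal S_{k-j}$ for some $j$. Since $k\geq4$, either both factors are nonempty or the link is $\mathcal S_{k-1}$. By Lemma \ref{conn}, the graph and all its links are connected. So all edges have the same label, and we call it $\lambda(a)$. Every bounding pair lies in a cycle of three curves, so the formula for $\theta$ follows from Lemma \ref{pairs} (ii).

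If $\sigma$ is a cycle of $k$ curves, then so is $\lambda(\sigma)$, and $\Phi_*\sigma=\lambda(\sigma)$ by Lemma \ref{pairs} (i). Write $\partial W=\sigma_1\cap\sigma_2$ for two such cycles. Then $\Phi_*W$ is a two-holed torus whose boundary lies in $\Phi_*\sigma_1\cap\Phi_*\sigma_2$. By Lemma \ref{pairs} (iii), this boundary is $\theta(\partial W)$.
\end{proof}

\begin{lemma}\label{edge}
The map $\lambda:\mathcal N(R)\to\mathcal N(R)$ is edge-preserving.
\end{lemma}

\begin{proof}
Let $a,a'$ be joined in $\mathcal N(R)$. If they form a bounding pair, we use Lemma \ref{lambda}. So suppose that $a\cup a'$ does not separate $R$.

We build $R$ from a four-holed sphere $Z$. Join two of its boundary curves by a two-holed torus, and join the other two by a chain of $k-2\geq2$ two-holed tori. The resulting decomposition $\sigma$ is the union of a bounding pair $\alpha$ and a cycle $\tau$ of $k-1$ curves. By change of coordinates we may assume that $a\in\alpha$ and $a'\in\tau$. By Lemma \ref{pairs} (i), $\lambda(\sigma)\subset\Phi_*\sigma$. So $\lambda(a)$ and $\lambda(a')$ are equal or disjoint.

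Suppose that they are equal. Since $\theta$ is injective, $\lambda(\alpha)\not\subset\lambda(\tau)$. So $\lambda(\sigma)$ is a cycle of $k$ curves, and it equals $\Phi_*\sigma$. In particular $\Phi_*Z$ is adjacent to only two blocks.

But $Z$ is adjacent to three two-holed tori. By Lemma \ref{lambda}, $\Phi_*$ is injective on two-holed tori. So by (B4), the image of each of the three is adjacent to $\Phi_*Z$. This is a contradiction.
\end{proof}

\begin{theorem}
Let $g\geq5$. Every coarse embedding $\Phi:\I\to\I$ is induced by a unique element of $Mod^*_R$.
\end{theorem}

\begin{proof}
By Lemma \ref{edge} and \cite[Theorem 1.1]{Ir2}, $\lambda$ is induced by some $h\in Mod^*_R$. By Lemma \ref{lambda}, $\Phi_*W=hW$ whenever the block $W$ is a two-holed torus. We apply (\ref{fin}) and Lemma \ref{finish} to finitely many such blocks whose boundaries fill $R$. So $\Phi$ is induced by $h$. Uniqueness follows from Theorem \ref{AA}.
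\end{proof}

\section{Coarse Equivalences of the Ample Subgroups}

In this section $g\geq7$. Let $\mathcal B(R)$ be the graph whose vertices are the two-holed tori with connected complement, with edges given by disjointness. Its vertices are the blocks of genus one.

\begin{lemma}\label{regions}
Every automorphism of $\mathcal B(R)$ is induced by an element of $Mod^*_R$.
\end{lemma}

\begin{proof}
Brendle-Margalit \cite[Theorem 1.7]{BM2} prove this for the disjointness graph of any $Mod^*_R$-invariant family of connected essential subsurfaces that satisfies three conditions. The graph must be connected. Some vertex must lie in a subsurface with connected boundary and genus less than $g/3$. Finally, there must be no holes and no corks. A hole is a vertex with a complementary component that contains no vertex, and corks occur only when the family contains annuli.

Our graph has no holes or corks. Each vertex lies in a subsurface with connected boundary and genus $2<g/3$. For connectivity, take the Humphries generators: the twists about a chain $c_1,\ldots,c_{2g}$ and about one boundary curve of a neighborhood $W$ of $c_1\cup c_2\cup c_3$. Only $t_{c_4}$ moves $W$. Both $W$ and $t_{c_4}(W)$ are joined to any vertex in the complement of $c_1\cup\cdots\cup c_4$. Since $Mod_R$ is transitive on the vertices, the graph is connected.
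\end{proof}

\begin{theorem}\label{CC}
Let $g\geq7$. Every coarse equivalence $\Phi:G\to G'$ between ample subgroups of $\I$ is induced by some $h\in Mod^*_R$, and $hGh^{-1}$ is commensurable with $G'$.
\end{theorem}

\begin{proof}
By Lemma \ref{inverse}, $\Phi_*$ is a bijection on blocks and on decompositions. By (B4) it preserves adjacency and nonadjacency in each decomposition.

A two-holed torus is adjacent to at most two blocks in any decomposition. Let $Z$ be a block of genus zero. Its complement is either connected of genus $g-3$, or has two components, each with two boundary curves, whose genera sum to $g-2$. So some component has genus at least two. In it we take two disjoint two-holed tori, each sharing one boundary curve with $Z$, and we complete to a decomposition by (B3). The other two boundary curves of $Z$ border other blocks. So $Z$ is adjacent to at least three blocks. Hence $\Phi_*$ permutes the vertices of $\mathcal B(R)$.

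Let $W,W'$ be joined in $\mathcal B(R)$. Their boundary curves are nonseparating, so each component of the complement of $W\cup W'$ has two or four boundary curves. By (B3), $W$ and $W'$ lie in a common decomposition. So $\Phi_*$ and its inverse are edge-preserving on $\mathcal B(R)$. By Lemma \ref{regions}, $\Phi_*$ agrees on $\mathcal B(R)$ with some $h\in Mod^*_R$. By (\ref{fin}) and Lemma \ref{finish}, $\Phi$ is induced by $h$. Finally $hGh^{-1}\approx\Phi(G)\approx G'$, so these two groups are commensurable.
\end{proof}

Theorem \ref{C} follows from Lemma \ref{ample} and Theorem \ref{CC}, since commensurable groups are coarsely equivalent.

\end{document}
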